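\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\diag}{\operatorname{diag}}

\title{On the Ekedahl--Serre question for modular and Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
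Ekedahl and Serre asked whether the genus of a complex curve is bounded once its Jacobian is isogenous to a product of elliptic curves. We prove that it is for the congruence curves coming from quaternion algebras over any fixed totally real field. Over $\Q$ this covers all modular curves, all Shimura curves and their Atkin--Lehner quotients. For a fixed algebra and arbitrary level, we find a simple factor over $\C$ of dimension $\gg\sqrt{\log\log g}$, where $g$ is the genus. We obtain the same bound for the absolutely simple factors in any asymptotically good family of curves over a finite field.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth, projective, geometrically connected curve $X$ over a field $k$, let $d(X)$ be the largest dimension of a simple isogeny factor of $\Jac(X)$ \emph{over the algebraic closure of $k$}, with $d(X)=0$ in genus zero. The Jacobian is called completely decomposable if $d(X)\le 1$. In 1993, Ekedahl and Serre \cite{ES93} found complex curves with this property in many genera up to $1297$, and raised the following problem.

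\begin{question}\label{q}
Is the genus of a complex curve with completely decomposable Jacobian bounded?
\end{question}

Modular curves are one of the main sources of examples. Many of those in \cite{ES93} are curves $X_0(N)$ or quotients of them. Paulhus and Sutherland \cite{PS25} found thirteen new genera among the curves $X_H$, and asked in which genera completely decomposable modular Jacobians exist. Auffarth \cite{Auf26} recently raised the record to $1777$ with a congruence subgroup of level $120$.

The known obstructions mostly concern decompositions over the ground field. Over a fixed finite field, the Jacobian of a curve of large genus has a large factor which is simple over that field. This is due to Tsfasman--Vl\u{a}du\c{t} \cite{TV97} and Serre \cite{Ser97}, and was made explicit by Elkies--Howe--Ritzenthaler \cite{EHR14}. The largest $\Q$-simple factor of $J_0(N)$ is studied in \cite{Ser97,Roy00,MS09,BPR}, and Yamauchi \cite{Yam07} (see also \cite{EHR14}) listed the $N$ for which $J_0(N)$ splits into elliptic curves over $\Q$. For square-free $N$ the $\Q$-simple factors stay simple over $\C$ \cite{Rib75}. In general they do not. For instance, a newform with complex multiplication contributes only elliptic factors, however large its coefficient field, and Auffarth's example does not split completely over $\Q$.

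Here we answer Question \ref{q} for all congruence curves over a given totally real field $F$. Let $B$ be a quaternion algebra over $F$ which is split at exactly one real place, and let $\D$ be the product of the finite primes ramified in $B$. Let $B^1\subset B_+^\times$ be the groups of elements whose reduced norm is $1$, respectively totally positive. Then $G=B^\times_+/F^\times$ is a subgroup of $\mathrm{PSL}_2(\R)$. A \emph{congruence group} of $B$ is a discrete subgroup $\Gamma\subset G$ containing the image of a principal congruence subgroup of $B^1$. We write $X_\Gamma$ for the compact Riemann surface obtained from $\Gamma\backslash\Hh$ by adding the cusps, if there are any, and $g_\Gamma$ for its genus.

\begin{theorem}\label{thm1}
For every totally real field $F$ there is an effectively computable $g_0(F)$ with the following property. If $\Gamma$ is a congruence group of any quaternion algebra over $F$ as above, and $\Jac(X_\Gamma)$ is isogenous over $\C$ to a product of elliptic curves, then $g_\Gamma\le g_0(F)$. Such groups $\Gamma$ fall into finitely many conjugacy classes in $\mathrm{PSL}_2(\R)$.
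\end{theorem}

In particular, the set of genera in the question of Paulhus and Sutherland is finite. It stays finite if one allows isogenies over $\C$, Atkin--Lehner quotients, and Shimura curves over $\Q$ of arbitrary discriminant.

When $B$ is split at two small primes, we can exclude factors of any bounded dimension, uniformly in $F$.

\begin{theorem}\label{thm2}
Suppose that $B$ is split at two primes of $F$ which have different residue characteristics and norms at most $q$. Then every congruence group $\Gamma$ of $B$ with $g_\Gamma\ge3$ satisfies
\[d(X_\Gamma)\gg\left(\frac{\log\log g_\Gamma}{\log q}\right)^{1/2},\]
with an absolute and effective implied constant.
\end{theorem}

Nothing is assumed about the level, which may be divisible by both primes. Thus $d(X_\Gamma)\gg\sqrt{\log\log g_\Gamma}$ for all congruence subgroups of $\mathrm{SL}_2(\Z)$ of genus at least $3$. It also follows that $g_\Gamma$ is bounded in terms of $d(X_\Gamma)$, the degree of $F$, and the number of primes dividing $\D$.

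Theorem \ref{thm2} is deduced from a result on arbitrary curves with many points over a finite field.

\begin{theorem}\label{thm3}
Let $0<\delta\le1$, and let $Y$ be a curve of genus $g\ge3$ over $\F_Q$ with $\#Y(\F_Q)\ge\delta g\sqrt Q$. Then
\[d(Y)\gg\delta^6\left(\frac{\log\log g}{\log Q}\right)^{1/2},\]
with an absolute and effective implied constant.
\end{theorem}

\begin{remark}
Unlike the results of \cite{TV97,Ser97,EHR14}, Theorem \ref{thm3} would be false without a hypothesis on the number of points: the Fermat curves of degree $p^m+1$ over $\F_p$ are supersingular and have unbounded genus. Kumar, Mondal, Ross and Xue \cite{KMRX26} have shown that only finitely many $J_0(N)$ are supersingular modulo a given prime. For levels prime to the characteristic, Theorem \ref{thm3} and Proposition \ref{prop:ihara} below extend this from supersingular reduction to any reduction whose absolutely simple factors have bounded dimension.
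\end{remark}

\subsubsection*{Outline of the proofs}

If $d(Y)$ is small, then every Frobenius eigenvalue of $Y$ has a power of small degree, although the eigenvalue itself may have large degree. When it does, many of its conjugates differ by roots of unity, so that their average is small. A curve with many points has a large Frobenius trace. Hence a positive proportion of its eigenvalues have small degree. There are few such numbers, and none of them can be repeated too often. This gives Theorem \ref{thm3}.

By a theorem of Ihara, $X_\Gamma$ has many points modulo any prime not dividing its level and discriminant. For Theorem \ref{thm2} we show that one of two given primes can be removed from the level while keeping a power of the genus, and without creating new simple factors.

For Theorem \ref{thm1} it remains to bound $\D$. The first prime of good reduction may now have norm as large as $\log g$, and Theorem \ref{thm3} is useless in that range. However, after removing all of the level, no forms with complex multiplication are left. A norm inequality then forbids Frobenius angles in an interval of length about $(\log g)^{-1/2}$. This interval is too long to be empty.

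\subsubsection*{Limits of the method}

Question \ref{q} remains open for general curves. By specialization and Belyi's theorem, it is equivalent to the genus bound for \emph{all} subgroups of finite index in $\mathrm{SL}_2(\Z)$, and we use the congruence condition throughout. Theorem \ref{thm1} is not uniform in $F$, because its proof needs a prime of good reduction of norm somewhat below $(\log g)^2$. For a similar reason, when $\D$ is unrestricted we exclude only $d(X_\Gamma)\le1$, and not $d(X_\Gamma)\le2$. Finally, the value of $g_0(\Q)$ given by the proof is far too large for a classification by computer.

\section{Proof of Theorem \ref{thm3}}

Implied constants are absolute unless a subscript indicates otherwise, and all of them are effective. In this section $Y$ is a curve of genus $g\ge2$ over $\F_Q$, with Frobenius eigenvalues
\[\alpha_j=\sqrt Q\,e^{i\theta_j},\qquad \theta_j\in[0,2\pi),\qquad 1\le j\le 2g.\]
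These are Weil $Q$-numbers, that is, algebraic integers all of whose conjugates have absolute value $\sqrt Q$.

For $x\in\overline\Q$, let $t(x)$ be the average of the conjugates of $x$. The map $t:\overline\Q\to\Q$ is $\Q$-linear and Galois invariant.

\begin{proposition}\label{prop:trace}
Let $\alpha$ be a Weil $Q$-number, and suppose that $\deg(\alpha^k)\le D$ for some $k\ge1$. Then
\[|t(\alpha)|\le2\sqrt Q\left(\frac{D}{\deg\alpha}\right)^{1/6}.\]
\end{proposition}

\begin{proof}
Let $n=[\Q(\alpha):\Q(\alpha^k)]$, so that $n\ge\deg(\alpha)/D$. The conjugates of $\alpha$ over $\Q(\alpha^k)$ are $\zeta_1\alpha,\dots,\zeta_n\alpha$ for distinct roots of unity $\zeta_a$. Put $\eta=(\zeta_1+\dots+\zeta_n)/n$. Then $t(\alpha)=t(\eta\alpha)$. Since $\eta$ lies in a cyclotomic field, $|\sigma\eta|^2=\sigma(\eta\overline\eta)$ for all $\sigma\in\Gal(\overline\Q/\Q)$, and the Cauchy--Schwarz inequality gives
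\[t(\alpha)^2\le Q\,t(\eta\overline\eta)=\frac{Q}{n^2}\sum_{a,b=1}^n t(\zeta_a/\zeta_b).\]
There are $\varphi(r)$ roots of unity of order $r$, and each satisfies $|t(\zeta)|\le1/\varphi(r)\le\sqrt{2/r}$. For fixed $a$ the $n$ ratios $\zeta_a/\zeta_b$ are distinct. Separating the orders $r\le n^{2/3}$ from the others, we get
\[\sum_{b=1}^n|t(\zeta_a/\zeta_b)|\le n^{2/3}+n\sqrt{2/n^{2/3}}\le3n^{2/3}.\]
Hence $t(\alpha)^2\le3Qn^{-1/3}$.
\end{proof}

Next we need two facts about the angles $\theta_j$. Both come from the positivity argument of Drinfeld and Vl\u{a}du\c{t} \cite{DV83}; estimates of the first kind also appear in \cite{MS09}. The second fact will be used only in Section \ref{sec:thm1}.

\begin{lemma}\label{lem:angles}
Let $M=\lfloor\log g/\log Q\rfloor$, and assume that $M\ge1$.
\begin{enumerate}
\item[(i)] Any given number occurs $O(g/M)$ times among the $\alpha_j$.
\item[(ii)] If $\#Y(\F_Q)\ge g\sqrt Q/4$ and $M$ exceeds a certain absolute constant, then $\pi<\theta_j<\pi+400\pi/M$ for some $j$.
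\end{enumerate}
\end{lemma}

\begin{proof}
For $m\ge1$ put
\[c_m=\frac{\#Y(\F_{Q^m})}{gQ^{m/2}}\ge0,\qquad \varepsilon_m=\frac{Q^{m/2}+Q^{-m/2}}{g}.\]
Then $\sum_je^{\pm im\theta_j}=g(\varepsilon_m-c_m)$. Since $g\ge Q^M$, we have $\sum_{m\le M}\varepsilon_m\ll Q^{-M/2}\ll1/M$. Every real trigonometric polynomial $f(\theta)=\sum_{|m|\le M}\widehat f(m)e^{im\theta}$ satisfies
\begin{equation}\label{eq:explicit}
\frac1{2g}\sum_{j=1}^{2g}f(\theta_j)=\widehat f(0)+\sum_{m=1}^M(\varepsilon_m-c_m)\operatorname{Re}\widehat f(m).
\end{equation}
Taking for $f$ the Fej\'er kernel, which is non-negative, gives
\begin{equation}\label{eq:DV}
\sum_{m=1}^M\Big(1-\frac m{M+1}\Big)c_m\le1+O(1/M).
\end{equation}
Now let $f$ be the Fej\'er kernel centred at an arbitrary $\theta_0$. By \eqref{eq:DV}, the right-hand side of \eqref{eq:explicit} is $O(1)$. Since $f\ge0$ and $f(\theta_0)=M+1$, this proves (i).

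For (ii), let $M'=\lfloor M/10\rfloor$ and $\lambda=20/(M'+1)\le200/M$. Let $\chi$ be the indicator function of the open arc $(\pi,\pi+2\pi\lambda)$. Selberg's minorant \cite[Chapter 1]{Mon94} is a real trigonometric polynomial $f\le\chi$ of degree at most $M'$ with
\[\widehat f(0)=\lambda-\frac1{M'+1}=\frac{19}{20}\lambda.\]
It follows that $|\widehat f(m)-\widehat\chi(m)|\le\lambda/20$, and so $|\widehat f(m)|\le21\lambda/20$, for all $m$. For large $M$ we have $\operatorname{Re}\widehat\chi(1)\le-\lambda/2$, whence $\operatorname{Re}\widehat f(1)\le0$. Moreover $c_1\ge1/4$, so for large $M$ the bound \eqref{eq:DV} gives
\[\sum_{m=2}^{M'}c_m+\sum_{m=1}^{M'}\varepsilon_m\le\frac{10}9-\frac14+O(1/M)\le\frac78.\]
The right-hand side of \eqref{eq:explicit} is therefore at least $(\frac{19}{20}-\frac{21}{20}\cdot\frac78)\lambda>0$. Hence $\chi(\theta_j)>0$ for some $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
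Let $d=d(Y)\ge1$. We may assume that $g\ge8Q/\delta$, since otherwise $\log\log g\ll\delta^{-1}\log Q$ and there is nothing to prove.

The decomposition of $\Jac(Y)$ into absolutely simple factors is defined over some $\F_{Q^k}$. Thus $\deg(\alpha_j^k)\le2d$ for all $j$. The multiset of the $\alpha_j$ is Galois stable, so
\[\Big|\sum_jt(\alpha_j)\Big|=\Big|\sum_j\alpha_j\Big|\ge\#Y(\F_Q)-Q-1\ge\frac34\delta g\sqrt Q.\]
Put $D_0=2d(8/\delta)^6$. By Proposition \ref{prop:trace}, each $\alpha_j$ of degree greater than $D_0$ has $|t(\alpha_j)|\le\delta\sqrt Q/4$. These contribute at most $\delta g\sqrt Q/2$ in total. As $|t(\alpha_j)|\le\sqrt Q$ always, at least $\delta g/4$ indices $j$ have $\deg\alpha_j\le D_0$.

By Lemma \ref{lem:angles}(i), there are then $\gg\delta M$ distinct Weil $Q$-numbers of degree at most $D_0$. The minimal polynomial of such a number has integer coefficients of size at most $(2\sqrt Q)^{D_0}$, so there are at most $Q^{O(D_0^2)}$ of them. Therefore
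\[\log\log g\le\log(2M\log Q)\ll D_0^2\log Q\ll\delta^{-12}d^2\log Q.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

Let $\mu(\Gamma)$ be the hyperbolic area of $\Gamma\backslash\Hh$. Every congruence group satisfies
\begin{equation}\label{eq:area}
\max\Big(\frac\pi{21},\,4\pi(g_\Gamma-1)\Big)\le\mu(\Gamma)\le\frac{128\pi}3(g_\Gamma+1).
\end{equation}
The lower bound holds for all Fuchsian lattices. The upper bound combines Zograf's inequality \cite{Zog91} with the spectral gap $\lambda_1\ge3/16$ for congruence groups; see \cite{LMR06}.

A hat on an algebra or group denotes its finite adelic points. For a compact open subgroup $U\subset\widehat B^1$, let $\Delta(U)$ be the image of $U\cap B^1$ in $G$. By strong approximation, $B^1$ is dense in $\widehat B^1$. Hence $[\Delta(U'):\Delta(U)]=[U':U]$ whenever $-1\in U\subset U'$. Given a congruence group $\Gamma$, let $\Gamma^1$ be its preimage in $B^1$, and let $U_\Gamma$ be the closure of $\Gamma^1$ in $\widehat B^1$. This is a compact open subgroup normalized by $\Gamma$, and $U_\Gamma\cap B^1=\Gamma^1$.

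For $\p\nmid\D$, the group $G$ acts on the Bruhat--Tits tree whose vertices are the maximal orders of $B_\p\cong M_2(F_\p)$. For a vertex $v$, let $U_v\subset B^1_\p\subset\widehat B^1$ be the norm one group of the corresponding order. It is a maximal compact subgroup of $B_\p^1$, and $v$ is its only fixed point in the tree. We call $\Gamma$ \emph{good at $\p$} if $\p\nmid\D$ and $U_\Gamma\supset U_v$ for some vertex $v$. In that case $\Gamma$ normalizes $U_\Gamma\cap B^1_\p=U_v$, so it fixes $v$. Every congruence group is good at all but finitely many primes.

The next result is essentially due to Ihara \cite{Iha81,Iha99}. We derive it from the congruence relation, since we need it for groups which may have torsion and need not lie in the image of $B^1$.

\begin{proposition}\label{prop:ihara}
Let $\Gamma$ be good at $\p$, and let $q=\Nm\p$. There is a curve $Y$ of genus $g_\Gamma$ over $\F_{q^2}$ such that
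\[d(Y)\le d(X_\Gamma)\qquad\text{and}\qquad\#Y(\F_{q^2})\ge(q-1)(g_\Gamma-1).\]
\end{proposition}

\begin{proof}
Let $v$ be the vertex fixed by $\Gamma$, and let $K_\p$ be the unit group of the corresponding order. We choose a compact open subgroup $K=K_\p K^\p$ of $\widehat B^\times$, with $K^\p$ small, as follows.

First take $K$ with $K\cap\widehat B^1\subset U_\Gamma$, and let $E=F^\times\cap K$, a subgroup of finite index in the units of $F$. By Chevalley's theorem \cite{Che51}, we can shrink $K^\p$ so that every unit of $F$ which is a reduced norm from $K$ is the square of an element of $E$. Then $K\cap B^\times_+\subset E\,\Gamma^1$. Finally, replace $K$ by the intersection of its finitely many $\Gamma$-conjugates. The image $\Delta$ of $K\cap B_+^\times$ in $G$ is now a normal subgroup of finite index in $\Gamma$.

Let $\mathcal M$ be the canonical model over $F$ of the Shimura curve
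\[B^\times_+\backslash\big(\Hh\times\widehat B^\times/K\big),\]
compactified if $B=M_2(\Q)$. The geometric component containing the points $[z,1]$ is $X_\Delta$. An element $\gamma\in\Gamma$ acts on $X_\Delta$ as the restriction of right translation by $\tilde\gamma^{-1}$, where $\tilde\gamma\in B_+^\times$ is a lift. This translation is an automorphism of $\mathcal M$ defined over $F$.

We use the following standard facts (\cite{Mor81,Car86a}, and \cite{DR73} for modular curves). For $K^\p$ small, $\mathcal M$ has a smooth projective model at $\p$, to which right translations by the normalizer of $K$ extend. The Frobenius $\Phi$ of the special fibre satisfies the congruence relation
\begin{equation}\label{eq:congruence}
\Phi^2-T\Phi+qS=0
\end{equation}
on $\ell$-adic $H^0$ and $H^1$. Here $T$ and $S$ are the Hecke operators at $\p$ attached to $\diag(\varpi,1)$ and $\diag(\varpi,\varpi)$, where $\varpi$ is a uniformizer or the inverse of one, depending on the normalization of the canonical model.

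The operator $S$ comes from an automorphism of finite order which commutes with $\Phi$ and with the translations above. Hence $\Pi=\Phi^2S^{-1}$ is the Frobenius of a twist of the special fibre over $\F_{q^2}$, and on this twist the translations are still defined over $\F_{q^2}$. On $H^0$ we have $T=(q+1)P$ and $S=P^2$ for a permutation $P$ of the components which commutes with $\Phi$. There \eqref{eq:congruence} reads $(\Phi-P)(\Phi-qP)=0$. The second factor is invertible, so $\Phi=P$ and $\Pi=1$ on $H^0$.

The reduction of $X_\Delta$ is therefore a geometrically connected curve over $\F_{q^2}$ with an action of $\Gamma/\Delta$. Let $Y$ be the quotient. Taking invariants in cohomology gives
\[H^1(Y)=H^1(X_\Delta)^{\Gamma/\Delta}=H^1(X_\Gamma),\]
so $Y$ has genus $g_\Gamma$. Up to isogeny, $\Jac(X_\Gamma)$ is the image of $\sum_{\gamma\in\Gamma/\Delta}\gamma$ on $\Jac(X_\Delta)$, and $\Jac(Y)$ is the image of the same endomorphism on the reduction. Thus $\Jac(Y)$ is geometrically isogenous to a reduction of $\Jac(X_\Gamma)$, and $d(Y)\le d(X_\Gamma)$.

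It remains to count points. Let $R$ be the Hecke operator attached to $\diag(\varpi,\varpi^{-1})$. We have $T^2S^{-1}=R+q+1$, so \eqref{eq:congruence} gives
\begin{equation}\label{eq:Pi}
\Pi+q^2\Pi^{-1}=T^2S^{-1}-2q=R-(q-1).
\end{equation}
The correspondence $R$ preserves $X_\Delta$, is effective, and has both degrees equal to $q^2+q$. Its branches are maps $z\mapsto\beta z$ with $\beta\in G$ and $\beta v\ne v$. Since $\Gamma$ fixes $v$, none of the correspondences $\gamma R$ with $\gamma\in\Gamma$ contains the diagonal. Their Lefschetz numbers are therefore non-negative, that is,
\[\tr\big(\gamma R\mid H^1(X_\Delta)\big)\le2(q^2+q).\]
Averaging over $\Gamma/\Delta$ gives $\tr(R\mid H^1(X_\Gamma))\le2(q^2+q)$. On $H^1(Y)$ the operators $\Pi$ and $q^2\Pi^{-1}$ have the same trace. By \eqref{eq:Pi},
\[\#Y(\F_{q^2})=q^2+1-\tr\big(\Pi\mid H^1(Y)\big)\ge q^2+1-(q^2+q)+(q-1)g_\Gamma,\]
which is the required bound.
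\end{proof}

We now explain how to make $\Gamma$ good at prescribed primes. Let $\p\nmid\D$. The orbits of $\Gamma$ on the tree at $\p$ are finite, so $\Gamma$ preserves a vertex or an edge. Let $v_\p$ be such a vertex, or an endpoint of such an edge. Since $B^1_\p$ acts without inverting edges, $U_\Gamma$ fixes $v_\p$.

For a finite set $\Sigma$ of primes not dividing $\D$, let $\Gamma^0_\Sigma$ be the subgroup of $\Gamma$ fixing $v_\p$ for all $\p\in\Sigma$, and put
\[U_\Sigma=\prod_{\p\in\Sigma}U_{v_\p},\qquad I_\Sigma=[U_\Sigma:U_\Sigma\cap U_\Gamma],\qquad\Gamma_\Sigma=\Gamma^0_\Sigma\cdot\Delta(U_\Sigma U_\Gamma).\]
Here $U_\Sigma U_\Gamma$ is a compact open subgroup normalized by $\Gamma_\Sigma^0$, and $\Gamma^0_\Sigma\cap\Delta(U_\Sigma U_\Gamma)=\Delta(U_\Gamma)$. So $\Gamma_\Sigma$ is a congruence group containing $\Gamma^0_\Sigma$ with index $I_\Sigma$. It is good at the primes in $\Sigma$ and at all primes where $\Gamma$ is good. Since $[\Gamma:\Gamma^0_\Sigma]\le2^{|\Sigma|}$,
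\begin{equation}\label{eq:index}
\mu(\Gamma)/I_\Sigma\le\mu(\Gamma_\Sigma)\le2^{|\Sigma|}\mu(\Gamma)/I_\Sigma.
\end{equation}
When $\Sigma=\{\p\}$ we use the subscript $\p$. Note that $\Gamma_\p$ need not contain $\Gamma$.

\begin{lemma}\label{lem:remove}
For every $\p\nmid\D$, the Jacobian of $X_{\Gamma_\p}$ is an isogeny factor of $\Jac(X_\Gamma)$.
\end{lemma}

\begin{proof}
If $\Gamma^0_\p=\Gamma$, then $X_\Gamma$ covers $X_{\Gamma_\p}$. Otherwise take $w\in\Gamma\smallsetminus\Gamma^0_\p$. Pulling back from $X_{\Gamma_\p}$ to $X_{\Gamma^0_\p}$ and taking the trace to $X_\Gamma$ defines the map $\omega\mapsto\omega+w^*\omega$ on holomorphic differentials. This map is induced by a homomorphism of Jacobians, so it suffices to show that it is injective.

Suppose that $\omega=-w^*\omega$. As a differential on $\Hh$, $\omega$ is then invariant under the group $\Lambda$ generated by $\Gamma_\p$ and $w^{-1}\Gamma_\p w$. The only fixed points of these two groups in the tree are $v_\p$ and $w^{-1}v_\p\neq v_\p$ respectively. So $\Lambda$ has no fixed point, hence no finite orbit, and it contains the lattice $\Gamma_\p$ with infinite index. Thus $\Lambda$ is Zariski dense and not discrete, which makes it dense in $\mathrm{PSL}_2(\R)$. It follows that $\omega$ is invariant under the rotations about every point of $\Hh$, and so $\omega=0$.
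\end{proof}

Removing one prime may destroy almost all of the area. The next lemma shows that this cannot happen for two different primes.

\begin{lemma}\label{lem:two}
Let $\p_1,\p_2\nmid\D$ have different residue characteristics and norms at most $q$. Then $\mu(\Gamma_\p)\ge\mu(\Gamma)^{1/2}/(6q^2)$ for some $\p\in\{\p_1,\p_2\}$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{\p_1,\p_2\}$. By \eqref{eq:area} and \eqref{eq:index},
\[I_\Sigma\le\frac{4\mu(\Gamma)}{\pi/21}\le27\mu(\Gamma).\]
Put $V=U_\Sigma\cap U_\Gamma$ and $V_i=U_{\p_i}\cap U_\Gamma$. By Goursat's lemma, the finite group $V/V_1V_2$ is a quotient of a closed subgroup of $U_{\p_i}$, for both $i=1$ and $i=2$. If $p_i$ is the residue characteristic of $\p_i$, the prime-to-$p_i$ part of its order therefore divides $(\Nm\p_i)^2-1$. As $p_1\ne p_2$, the order is at most $q^4$. Hence
\[I_{\p_1}I_{\p_2}=[U_\Sigma:V_1V_2]\le27q^4\mu(\Gamma).\]
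One of the two indices is thus at most $6q^2\mu(\Gamma)^{1/2}$, and we conclude by \eqref{eq:index}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $g_\Gamma\ge q^{100}$, since otherwise the claim follows from $d(X_\Gamma)\ge1$. Take $\p$ as in Lemma \ref{lem:two}, and let $g$ be the genus of $X_{\Gamma_\p}$. By \eqref{eq:area} we have $g+1\ge g_\Gamma^{1/2}/(1000q^2)$, so that $g\ge g_\Gamma^{1/4}$.

Apply Proposition \ref{prop:ihara} to $\Gamma_\p$. We obtain a curve $Y$ of genus $g$ over $\F_Q$, with $Q=(\Nm\p)^2\le q^2$ and $\#Y(\F_Q)\ge g\sqrt Q/4$. By Lemma \ref{lem:remove} and Theorem \ref{thm3},
\[d(X_\Gamma)\ge d(X_{\Gamma_\p})\ge d(Y)\gg\left(\frac{\log\log g_\Gamma}{\log q}\right)^{1/2}.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

For a maximal order $\Oc$ of $B$, let $\Gamma_\Oc$ be its normalizer in $G$. This is a congruence group, and it is good at every $\p\nmid\D$. Moreover, $U_{\Gamma_\Oc}$ contains $B^1_\rr$ for every $\rr\mid\D$. We first reduce to groups of this form.

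\begin{lemma}\label{lem:maximal}
For every congruence group $\Gamma$ of $B$ there is a maximal order $\Oc$ such that
\[d(X_{\Gamma_\Oc})\le d(X_\Gamma)\qquad\text{and}\qquad g_{\Gamma_\Oc}+1\gg_F(\Nm\D)^{1/2}.\]
\end{lemma}

\begin{proof}
Applying Lemma \ref{lem:remove} finitely many times, we may assume that $\Gamma$ is good at every $\p\nmid\D$. It then fixes a unique vertex at each such prime, and for almost all $\p$ this vertex is the completion of one fixed maximal order. So these vertices come from a maximal order $\Oc$. We have $\Gamma\subset\Gamma_\Oc$, which gives the first inequality.

By the volume formula \cite{Bor81}, the image of $\Oc\cap B^1$ in $G$ has coarea $\gg_F\prod_{\rr\mid\D}(\Nm\rr-1)$. The reduced norm embeds the quotient of $\Gamma_\Oc$ by this image into the group of classes in $F^\times/F^{\times2}$ with even valuation at all $\p\nmid\D$. The latter group has order $\ll_F\prod_{\rr\mid\D}2$. Hence
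\[\mu(\Gamma_\Oc)\gg_F\prod_{\rr\mid\D}\frac{\Nm\rr-1}{2}\gg_F(\Nm\D)^{1/2},\]
and the second inequality follows from \eqref{eq:area}.
\end{proof}

For these groups, a small value of $d(X_\Gamma)$ forces a gap among the Frobenius angles. The degree estimate in the proof below is a form of Ribet's analysis of inner twists \cite{Rib80}. The norm inequality which turns it into a gap was used for Hecke fields by Bettin, Perret-Gentil and Radziwi\l\l\ \cite[Proposition 1]{BPR}.

\begin{proposition}\label{prop:gap}
Suppose that $\D\ne(1)$ and $\Gamma=\Gamma_\Oc$. Let $\p\nmid\D$ have norm $q$, and let $Y$ be the curve constructed in the proof of Proposition \ref{prop:ihara}. If $qe^{i\theta}$ is a Frobenius eigenvalue of $Y$, with $\theta\in[0,2\pi)$ and $\theta\ne\pi$, then
\[|\theta-\pi|\ge2(4q)^{-d(X_\Gamma)/2}.\]
\end{proposition}

\begin{proof}
Put $d=d(X_\Gamma)$ and
\[y=qe^{i\theta}+qe^{-i\theta}+2q=4q\cos^2(\theta/2).\]
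This is a non-zero algebraic integer whose conjugates all lie in $[0,4q]$. We will show that $\deg y\le d$. Since the norm of $y$ is at least $1$, this gives $y\ge(4q)^{1-d}$. The proposition then follows from $|\cos(\theta/2)|\le|\theta-\pi|/2$.

We keep the notation of the proof of Proposition \ref{prop:ihara}. Fix a prime $\rr\mid\D$, a rational prime $\ell$ coprime to $\p\rr$, and an embedding $\overline\Q\subset\overline\Q_\ell$. We use the following description of the cohomology of $\mathcal M$; see \cite{Car86b}. There is a Hecke and Galois equivariant decomposition
\[H^1(\mathcal M_{\overline F},\overline\Q_\ell)=\bigoplus_\xi\xi^K\otimes\rho_\xi,\]
where $\xi$ runs over the finite parts of the automorphic representations of weight two, and each $\rho_\xi$ is two-dimensional. If $a_\xi$ and $s_\xi$ are the eigenvalues of $T$ and $S$ on $\xi^K$, then $\rho_\xi(\Phi)$ has trace $a_\xi$ and determinant $qs_\xi$. If the local component $\xi_\rr$ is a character, then it corresponds to a twist of the Steinberg representation, and the image under $\rho_\xi$ of the inertia group at $\rr$ contains a non-trivial unipotent element.

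Let $e_\xi$ be the projector onto the summand indexed by $\xi$. It is defined on Betti cohomology with coefficients in $\overline\Q$. An element $\sigma\in\Gal(\overline\Q/\Q)$, acting on the coefficients, sends it to another such projector $e_{\xi^\sigma}$, with $a_{\xi^\sigma}=\sigma(a_\xi)$ and $s_{\xi^\sigma}=\sigma(s_\xi)$.

View $W=H^1(X_\Gamma,\Q)$ as a subspace of $H^1(\mathcal M(\C),\Q)$, by pulling back to $X_\Delta$ and extending by zero. Right translation by $U_\Gamma=\Gamma^1(K\cap\widehat B^1)$ preserves $X_\Delta$ and acts on it through $\Gamma$. Therefore $B^1_\rr$ fixes $W$ pointwise. Suppose that $e_\xi W\ne0$. Then $\xi_\rr$ has a non-zero $B^1_\rr$-fixed vector, so it is a character. The representation $\rho_\xi$ is semisimple \cite{Fal83} and its image contains a non-trivial unipotent element. Hence the Zariski closure of the image contains $\mathrm{SL}_2$. In particular, $\rho_\xi$ is irreducible on every open subgroup of $\Gal(\overline F/F)$.

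By \eqref{eq:Pi}, $y$ is an eigenvalue of $T^2S^{-1}$ on $W$. So there is a $\xi$ with $e_\xi W\neq0$ and
\begin{equation}\label{eq:y}
y=\frac{a_\xi^2}{s_\xi}=q\,\frac{(\tr\rho_\xi(\Phi))^2}{\det\rho_\xi(\Phi)}.
\end{equation}
Write $W=\bigoplus_iH^1(A_i,\Q)$, where the $A_i$ are simple factors of $\Jac(X_\Gamma)$. Choose a finite Galois extension $L/F$ over which the components of $\mathcal M$ and this decomposition are defined. We have $e_\xi H^1(A,\Q)\ne0$ for some $A=A_i$. As $H^1(A,\Q)$ is a rational subspace, $e_{\xi^\sigma}H^1(A,\Q)\ne0$ for all $\sigma$. Consequently the restriction of each $\rho_{\xi^\sigma}$ to $\Gal(\overline F/L)$ is a two-dimensional irreducible quotient of $H^1(A,\overline\Q_\ell)$. These restrictions thus fall into at most $\dim A\le d$ isomorphism classes.

If $\rho_{\xi^\sigma}$ and $\rho_{\xi^{\sigma'}}$ have isomorphic restrictions, then by Schur's lemma one is the twist of the other by a character of $\Gal(L/F)$. The right-hand side of \eqref{eq:y} is unchanged by twisting, so $\sigma(y)=\sigma'(y)$. Hence $y$ has at most $d$ conjugates.
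\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\Gamma$ be a congruence group of an algebra $B$ over $F$, with $d(X_\Gamma)\le1$. We claim that $\Nm\D\ll_F1$. Assume that $\Nm\D$ is large in terms of $F$, take $\Oc$ as in Lemma \ref{lem:maximal}, and put $g=g_{\Gamma_\Oc}$. Then $d(X_{\Gamma_\Oc})\le1$ and $\log g\gg\log\Nm\D$.

By the prime ideal theorem for $F$, there is a prime $\p\nmid\D$ of norm $q\ll_F\log\Nm\D$. Let $Y$ be the curve over $\F_{q^2}$ attached to $\Gamma_\Oc$ and $\p$. It has genus $g$ and at least $gq/4$ rational points, and
\[M=\left\lfloor\frac{\log g}{2\log q}\right\rfloor\gg_F\frac{\log\Nm\D}{\log\log\Nm\D}.\]
Lemma \ref{lem:angles}(ii) provides a Frobenius angle $\theta$ of $Y$ with $0<\theta-\pi<400\pi/M$. On the other hand, Proposition \ref{prop:gap} gives $\theta-\pi\ge q^{-1/2}$. Thus
\[\frac{\log\Nm\D}{\log\log\Nm\D}\ll_F q^{1/2}\ll_F(\log\Nm\D)^{1/2},\]
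which proves the claim.

It follows that $B$ is split at two primes of different residue characteristics whose norms are bounded in terms of $F$. Theorem \ref{thm2} now gives $g_\Gamma\le g_0(F)$, with an effective $g_0(F)$. By \eqref{eq:area}, $\mu(\Gamma)$ is bounded as well. Finally, by a theorem of Borel \cite{Bor81}, there are only finitely many conjugacy classes of arithmetic Fuchsian groups of bounded coarea.
\end{proof}

\end{document}
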